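\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\im}{Im}

\title[Scars on hyperbolic surfaces]{Scars on compact hyperbolic surfaces carry at most $12/25$ of the mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Liouville part of a semiclassical measure on a compact hyperbolic surface weighs at least $13/12$ times as much as its zero-entropy part. In particular, closed geodesics carry at most $12/25$ of the mass, whereas the sharp constant for quantum cat maps is $1/2$. The proof uses twisted horocycle integrals to rule out revivals for a definite time beyond the Ehrenfest time, and a rising sun argument to turn this into a bound on the mass.
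\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact connected oriented surface of curvature $-1$, and take a sequence of eigenfunctions
\[
\Delta\phi+(\tfrac14+r^2)\phi=0,\qquad \|\phi\|_2=1,\qquad r\to\infty .
\]
A \emph{semiclassical measure} is a weak limit $\mu$ of their microlocal lifts. It is a probability measure on the unit tangent bundle, invariant under the geodesic flow. In its ergodic decomposition, let $w_L$ be the weight of the Liouville measure and $w_0$ the total weight of the components of entropy zero. Any mass on closed geodesics, called a \emph{strong scar}, counts towards $w_0$.

\begin{theorem}\label{thm:main}
Every semiclassical measure on $M$ satisfies
\[
w_L\ \ge\ \frac{13}{12}\,w_0 .
\]
In particular $w_0\le 12/25$, and the union of all closed geodesics has mass at most $12/25$.
\end{theorem}

No arithmetic or genericity assumption is made on $M$. The constant is $1+\frac16\cdot\frac12$. Here $\frac16$ is the exponent saved in twisted horocycle integrals, and $r^{1/2}$ is the greatest length of horocycle to which we apply that saving.

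The relevant time scale is the \emph{Ehrenfest time} $\log r$. Roughly speaking, a wave that follows a set of zero entropy at one moment is equidistributed one Ehrenfest time away. On its own, this allows a wave to spend half of its time on a scar. We show that each stay on the scar forces a period of equidistribution that is longer than the stay itself.

Section~\ref{sec:lifts} constructs two lifts of $\phi$, one adapted to the future and one to the past. Section~\ref{sec:outline} uses them to define random itineraries and states the main estimate, Lemma~\ref{lem:overlap}. That estimate is split into ranges of scales in Section~\ref{sec:split}. The bound for a single range is in Section~\ref{sec:horo}, and a union bound completes the estimate in Section~\ref{sec:overlap}. Section~\ref{sec:sun} counts the extra time gained. We prove the theorem in Section~\ref{sec:collect} and describe its limitations in Section~\ref{sec:conc}.

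The background is the quantum unique ergodicity conjecture of Rudnick and Sarnak \cite{RS}, which predicts $w_L=1$. Lindenstrauss \cite{L2} proved it for Hecke eigenfunctions on compact congruence surfaces. For general $M$, Anantharaman \cite{A} showed that $\mu$ has positive entropy, and Anantharaman--Nonnenmacher \cite{AN} showed that it has at least half the maximal entropy. This gives $w_0\le1/2$. Dyatlov--Jin \cite{DJ} proved that $\mu$ has full support. See \cite{N} for a recent survey. The closest antecedent of Theorem~\ref{thm:main} concerns quantum cat maps. There Faure--Nonnenmacher \cite{FN} proved that the Lebesgue part weighs at least as much as the atomic part, and the examples of Faure--Nonnenmacher--De Bi\`evre \cite{FND} have weight $1/2$ on each. A constant below $1/2$ must therefore use a feature that cat maps lack. Ours is the theorem of Flaminio--Forni--Tanis \cite{FFT}, a quantitative form of the absence of nonconstant eigenfunctions for the horocycle flow. We fall short of excluding strong scars altogether.

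\section{Two microlocal lifts}\label{sec:lifts}

Put $G=\mathrm{PSL}_2(\R)$ and identify the unit tangent bundle with $S=\Gamma\backslash G$. The Liouville measure is the Haar probability measure $dg$, and we normalize $\phi$ with respect to it. Write
\[
a_t=\begin{pmatrix}2^{t/2}&0\\0&2^{-t/2}\end{pmatrix},\quad
u(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\quad
k_\theta=\begin{pmatrix}\cos\theta&-\sin\theta\\ \sin\theta&\cos\theta\end{pmatrix}.
\]
The geodesic flow, with time measured in units of $\log 2$, is $g\mapsto ga_t$. Let $H,U_+,U_-$ be the vector fields on $S$ given by $\mathrm{diag}(\frac12,-\frac12)$ and by the upper and lower elementary nilpotent matrices. Then $V=U_--U_+$ generates $k_\theta$.

The function $\phi$ generates a principal series representation in $L^2(S)$. We model it on $L^2(\R/\pi\Z,d\theta/\pi)$, with $\phi$ corresponding to $1$. With $\nu=\frac12+ir$, the action is
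\begin{gather*}
H=\nu\cos2\theta+\tfrac12\sin2\theta\,\partial_\theta,\qquad V=\partial_\theta,\\
U_+=-\nu\sin2\theta-\sin^2\theta\,\partial_\theta,\qquad
U_-=-\nu\sin2\theta+\cos^2\theta\,\partial_\theta .
\end{gather*}
Let $\Phi_+\in L^2(S)$ be the unit vector corresponding to a positive multiple of the periodization of $\exp(-r^{3/2}\theta^2)$. Define
\[
\cU=\exp(iV^2/4r),\qquad \Phi_-=\cU\Phi_+ .
\]
The operator $\cU$ is unitary on all of $L^2(S)$ and acts separately on each circle $\{gk_\theta\}$. The vector $\Phi_-$ corresponds to a multiple of the periodization of $\exp(-A\theta^2)$, where
\[
A=(r^{-3/2}+i/r)^{-1}=-ir+r^{1/2}+O(1).
\]
The two Gaussians have widths $r^{-3/4}$ and $r^{-1/4}$. On the second, $U_-$ acts as multiplication by $O(r^{1/2}|\theta|+r|\theta|^3)$. Direct differentiation thus gives
\begin{equation}\label{eq:derivs}
\|U_\pm\Phi_\pm\|\lesssim r^{1/4},\qquad
\|U_\mp\Phi_\pm\|\lesssim r^{3/4},\qquad
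\|(H-ir)\Phi_\pm\|\lesssim r^{1/2}.
\end{equation}

The next lemma is a variant of the construction of Zelditch \cite{Z}, Wolpert \cite{W} and Lindenstrauss \cite{L1}.

\begin{lemma}\label{lem:lifts}
We have $|\Phi_+|^2dg\to\mu$. Moreover, for every smooth $p$ on $S$,
\begin{align}
\Big|\int (Hp)|\Phi_\pm|^2\Big|&\lesssim r^{-1/2}\|Hp\|_\infty+r^{-1/4}\|U_\pm p\|_\infty+r^{-3/4}\|U_\mp p\|_\infty,\label{eq:inv}\\
\|\cU p\Phi_+-p\Phi_-\|&\lesssim r^{-1/4}\|Vp\|_\infty+r^{-1}\|V^2p\|_\infty.\label{eq:comm}
\end{align}
\end{lemma}

\begin{proof}
Let $\phi_m$ correspond to $e^{2im\theta}$. Fix a smooth $p$ with $Vp=2ijp$, and put $c_m=\langle p\phi_m,\phi_{m+j}\rangle$. The number $c_0$ is Zelditch's microlocal lift evaluated at $p$, so it tends to $\int p\,d\mu$. (Conventions differ by a reversal of direction, which preserves $w_0$ and $w_L$.) The operators $H\mp\frac i2(U_++U_-)$ send $\phi_m$ to $(\nu\pm m)\phi_{m\pm1}$. Integration by parts gives
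\[
(\nu+m)c_{m+1}=(\nu+m+j)c_m+O_p(1),
\]
so $c_m=c_0+O_p(|m|/r)$. The coefficients of $\Phi_+$ in the basis $\phi_m$ form a Gaussian of width $r^{3/4}$. Hence $\int p|\Phi_+|^2=c_0+o(1)$. Such $p$ span a dense subspace of $C(S)$, which proves the convergence.

The Casimir operator $H^2+\frac12(U_+U_-+U_-U_+)$ acts on $\Psi=\Phi_\pm$ by a real scalar. Multiplying by $\overline\Psi$ and taking imaginary parts yields
\[
H\im(\overline\Psi H\Psi)+\tfrac12U_+\im(\overline\Psi U_-\Psi)+\tfrac12U_-\im(\overline\Psi U_+\Psi)=0 .
\]
Integrate against $p$ and write $\im(\overline\Psi H\Psi)=r|\Psi|^2+\im(\overline\Psi(H-ir)\Psi)$. Then \eqref{eq:derivs} gives \eqref{eq:inv}. Finally, \eqref{eq:comm} follows from Duhamel's formula, because $[V^2,p]=2(Vp)V+V^2p$ and $\|V\Phi_+\|\lesssim r^{3/4}$.
\end{proof}

\section{Outline of the proof: Itineraries}\label{sec:outline}

Fix $0<\eta\le1/60$, which will tend to $0$ at the very end. Set
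\[
\vartheta=\tfrac56+\eta,\qquad \delta=2^{-\lceil\eta^{-6}\rceil-2}\,\eta .
\]
We will choose a large integer $n$, then a large integer $m_0$, and then let $r\to\infty$. The notation $o(1)$ refers to this last limit.

Let $B_m\subset G$ consist of the matrices whose entries are at most $4$ in absolute value and whose lower left entry is at most $4\cdot2^{-m}$ in absolute value. This set is closed under inversion. Let $h(g)$ be the entropy, in bits, of $a_1$ on the ergodic component of $g$, and put $S_0=\{h=0\}$. Liouville measure is the unique measure of maximal entropy \cite{Bo}, and its entropy is $1$. So there is $0<\kappa<1/2$ with $\mu(h\le1-2\kappa)\ge1-w_L-\eta$.

\begin{claim}\label{claim:thin}
For all large $n$ there are smooth $\alpha_0,\alpha_1:S\to[0,1]$ with
\[
\int|\alpha_0-1_{S_0}|\,d\mu\le\eta,\qquad \int\alpha_1\,d\mu\ge1-w_L-2\eta,
\]
whose supports are covered by at most $2^{\eta n/4}$ and $2^{(1-\kappa)n}$ sets $gB_n$, respectively.
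\end{claim}

\begin{proof}
Take a finite partition of $S$ of small diameter, and refine it along the times $0,1,\dots,n$. Each atom then lies in the interior of some $gB_n$. By the Shannon--McMillan--Breiman theorem, for almost every $g$ the atom of $g$ has measure at least $2^{-n(h(g)+\varepsilon)}$ for any fixed $\varepsilon>0$ and all large $n$. The stated numbers of atoms therefore cover $S_0$ and $\{h\le1-2\kappa\}$, up to measure tending to zero with $n$. Regularity of $\mu$ supplies the smooth functions.
\end{proof}

Let $\lambda=r/\pi$, and let $N$ be the largest integer with $2^{Nn}\le\lambda$. Thus an Ehrenfest time consists of $N$ steps of length $n$.

Given $g$, let $Z^i_j$ be independent variables in $\{0,1\}$ with means $\alpha_i(ga_{jn})$, for $i\in\{0,1\}$ and $j\in\Z$. We abbreviate $Z_j=Z^0_j$. For an event $\cA$ involving finitely many of them, write $p_\cA(g)$ for its probability, and define
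\[
\prob_\pm(\cA)=\int p_\cA|\Phi_\pm|^2\,dg .
\]
Intervals of indices always consist of integers. Put
\[
D_+=\big[(-\tfrac14+\tfrac\delta2)N,\ (\tfrac34-\tfrac\delta2)N\big],\qquad D_-=-D_+ .
\]

\begin{claim}\label{claim:stat}
Shifting an event with indices in $D_\pm$ by one step changes its $\prob_\pm$-probability by $O(Nr^{-\delta/2})$. For an event with indices in $D_+\cap D_-$, we have $\|\cU p_\cA\Phi_+-p_\cA\Phi_-\|=o(1)$, and hence $\prob_+(\cA)=\prob_-(\cA)+o(1)$. Both statements are uniform in the event.
\end{claim}

\begin{proof}
The function $p_\cA$ is a multilinear polynomial in the numbers $\alpha_i(ga_{jn})$, with first and second partial derivatives bounded by $2$. The derivatives of $\alpha_i(ga_{jn})$ along $H$ and $U_\pm$ are $O(1)$ and $O(2^{\mp jn})$, and its derivative along $V^2$ is $O(2^{2|j|n})$. Apply \eqref{eq:inv} to $p_\cA(ga_t)$ for $|t|\le n$, and apply \eqref{eq:comm} to $p_\cA$.
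\end{proof}

We refer to the first statement as \emph{stationarity}.

Call a window $[s,s+m)$ \emph{heavy} if the average of $Z_j$ over every terminal segment $[s',s+m)$, $s\le s'<s+m$, is at least $\vartheta$. A heavy window may begin with a run of zeros of length nearly $m/6$, and this is the source of our gain. The main estimate says that one Ehrenfest time before the start of a heavy window, the wave avoids the supports of both $\alpha_i$.

\begin{lemma}\label{lem:overlap}
The following holds if $n$, and then $m_0$, are large enough. Let $I\subset[0,3N/4)$ be an interval with $|I|\ge\delta N$, and let $i\in\{0,1\}$. Let $\cA$ be an event determined by $(Z_j)_{0\le j<3N/4}$, and $\cB$ an event determined by finitely many $Z^i_j$. Suppose that for every outcome in $\cA$ and every outcome in $\cB$, at least $\eta|I|$ indices $s\in I$ have both of these properties:
\begin{enumerate}
\item in the first outcome, some window $[s,s+m)$ with $m_0\le m\le N/2$ and $s+m\le3N/4$ is heavy;
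\item in the second outcome, $Z^i_{s-N}=1$.
\end{enumerate}
Then, uniformly in these data,
\begin{equation}\label{eq:overlap}
\langle\cU p_\cA\Phi_+,\,p_\cB\Phi_-\rangle=o(1)
\qquad\text{and}\qquad
\prob_+(\cA)+\prob_-(\cB)\le1+o(1).
\end{equation}
\end{lemma}

We use this twice. With $i=1$, it shows that the starting points of heavy windows have density at most about $w_L$. With $i=0$, it limits the length of a stay near $S_0$. The rising sun argument then shows that the same density is at least about $\frac{13}{12}w_0$.

\section{Splitting into scales}\label{sec:split}

Write $e(x)=e^{2\pi ix}$, and let $\cF$ be the Fourier transform with kernel $e(-x\xi)$. For $X,Y\subset\R$ and integers $a\le b$, let $X_b$ be the union of the dyadic intervals of length $2^{-b}$ meeting $X$. Let $Y^a$ be the union of those of length $2^a$ meeting $Y$. Define
\[
\cN_{a,b}=\sup_{P,Q}\big\|1_{Y^a\cap Q}\,\cF\,1_{X_b\cap P}\big\|\le1,
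\]
where $P$ and $Q$ range over dyadic intervals of lengths $2^{-a}$ and $2^b$. The following is a version on the line of the submultiplicativity used by Dyatlov--Jin \cite{DJ2} for discrete Cantor sets.

\begin{lemma}\label{lem:submult}
If $a\le b\le c$, then $\cN_{a,c}\le e^{6\pi}\cN_{a,b}\,\cN_{b,c}$.
\end{lemma}

\begin{proof}
By scaling we may take $b=0$. Write $x=k+y$ and $\xi=l+v$, with $k,l\in\Z$ and $y,v\in[0,1)$. Then
\[
e(-x\xi)=e(-yl)\,e(-kv)\,e(-yv).
\]
Multiplying a kernel by $e(\pm yv)$ increases the operator norm by a factor of at most $e^{2\pi}$, as one sees from the power series. So we may drop the last factor at this cost.

The remaining operator is a composition of two maps. The first acts for each fixed $k$ by the kernel $e(-yl)$. It sends functions on $X_c\cap[k,k+1)$ to sequences indexed by the unit intervals of $Y^0\cap Q$. The second acts for each fixed $l$ by the kernel $e(-kv)$. It sends sequences indexed by the unit intervals of $X_0\cap P$ to functions on $Y^a\cap[l,l+1)$. Regard sequences as step functions. Each of the two kernels then differs from $e(-x\xi)$ only by $e(-yv)$ and a unimodular function of one variable. Their norms are thus at most $e^{2\pi}\cN_{0,c}$ and $e^{2\pi}\cN_{a,0}$.
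\end{proof}

We also need to count the intervals that meet a set defined by an itinerary.

\begin{claim}\label{claim:count}
There is $C_0=C_0(M)$ with the following property. Let $E\subset S$ be covered by $A$ sets $g'B_n^4$, and let $g\in S$ and $\Sigma\subset\Z$. For $0\le s\le s'$, each dyadic interval of length $2^{-sn}$ contains at most
\[
(C_0A)^{|[s,s')\cap\Sigma|}\;2^{\,n|[s,s')\setminus\Sigma|}
\]
dyadic intervals of length $2^{-s'n}$ that meet $\{\theta:gk_\theta a_{jn}\in E\text{ for all }j\in\Sigma\}$.
\end{claim}

\begin{proof}
By induction it suffices to treat a single step $j\in\Sigma$. Put $t=jn$. As $\theta$ runs over an interval of length $2^{-t}$, a lift of $gk_\theta a_t$ to $G$ has bounded diameter. It therefore meets boundedly many lifts of each covering set. If $\theta$ and $\theta'$ land in the same lift, then $a_{-t}k_{\theta'-\theta}a_t\in B_n^8$. Its lower left entry $\pm2^t\sin(\theta'-\theta)$ is then $O(2^{-n})$, so $|\theta'-\theta|\lesssim2^{-t-n}$.
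\end{proof}

From now on, $n$ is so large that $C_0\le\min(2^{\eta n/4},2^{\kappa n/2})$.

\section{Input from the horocycle flow}\label{sec:horo}

We quote two theorems. There are $c_0\in(0,1)$ and a positive integer $d$, depending only on $M$, with the following property. For all $g\in S$, $L\ge2$, $0<|\tau|\le\tau_0$, and all smooth $f$ on $S$ of mean zero,
\begin{align}
\Big|\int_0^Lf(gu(v))\,dv\Big|&\lesssim\|f\|_{C^d}\,L^{1-c_0},\label{eq:burger}\\
\Big|\int_0^Lf(gu(v))\,e^{i\tau v}\,dv\Big|&\lesssim_{\tau_0}\|f\|_{C^d}\,|\tau|^{-1/6}L^{5/6}(\log L)^{1/2}.\label{eq:fft}
\end{align}
The first is due to Burger \cite{Bu}. The second follows from the compact case of Flaminio--Forni--Tanis \cite[Theorem 1.1]{FFT} when $|\tau|L\ge e$, and is trivial otherwise. Put
\[
c_1=c_0\eta/9,\qquad \gamma=c_1/(d+1).
\]
Neither constant depends on $n$.

Fix $g\in S$, $i\in\{0,1\}$ and finite sets $\Sigma,\Sigma'\subset\Z$. Consider
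\begin{equation}\label{eq:XY}
\begin{aligned}
X&=\{\theta: gk_\theta a_{jn}\in\supp\alpha_0\text{ for all }j\in\Sigma\},\\
Y&=\{\lambda\theta: gk_\theta a_{(j-N)n}\in\supp\alpha_i\text{ for all }j\in\Sigma'\}.
\end{aligned}
\end{equation}
For either value of $i$, the support of $\alpha_i$ is covered by $2^{(1-\kappa)n}$ sets $g'B_n$.

\begin{lemma}\label{lem:block}
Suppose that $[s,s+m)$ is heavy for the sequence $1_\Sigma$, where $s\ge0$, $m\le N/2$ and $s+m\le3N/4$. Suppose also that $1\le k\le\gamma m$ and $|\Sigma'\cap[s,s+k)|\ge\eta k/4$. Then
\[
\cN_{sn,(s+m)n}\le C_n\,2^{-\kappa\eta kn/16},
\]
where $C_n$ depends only on $M$, $\eta$ and $n$.
\end{lemma}

\begin{proof}
Put $L=2^{mn}$, and fix intervals $P,Q$ as in the definition of $\cN$. Translating and dilating, we replace $X_{(s+m)n}\cap P$ by a set $X'\subset[0,1]$ and $Y^{sn}\cap Q$ by a set $Y'\subset[0,L]$. This does not change the norm.

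Apply Claim~\ref{claim:count} to the terminal segments of the window. At most a fraction $\frac16-\eta$ of each lies outside $\Sigma$, so
\begin{equation}\label{eq:sparse}
|X'\cap[x-D/L,\,x+D/L]|\lesssim_nL^{-1}D^{1/6-\eta/2}\qquad(x\in\R,\ 1\le D\le L).
\end{equation}

Next we compare $Y'$ with a horocycle. Let $\lambda\theta_0$ be the left endpoint of $Q$, and put
\[
t=(s-N)n,\qquad g_0=gk_{\theta_0}a_t,\qquad \rho=2^{Nn}/\lambda\in(2^{-n},1].
\]
The point $v\in[0,L]$ corresponds to the angle $\theta_0+\omega$ with $\omega=2^t\rho v$. We have
\[
gk_{\theta_0+\omega}a_t=g_0\,u(-2^{-t}\tan\omega)\begin{pmatrix}\sec\omega&0\\2^t\sin\omega&\cos\omega\end{pmatrix}.
\]
Since $\omega\le2^{(s+m-N)n}$, the hypotheses on $s$ and $m$ give
\[
2^{-t}\omega^3\le2^{(2(s+m)+m-2N)n}\le1,\qquad 2^t\omega\le2^{-Nn/2}\le2^{-kn}.
\]
So the point above lies in $g_0u(-\rho v')B_{kn}$ whenever $|v'-v|\le1$. Consequently $g_0u(-\rho v)\in EB_{kn}$ for all $v\in Y'$, where
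\[
E=\{g': g'a_{jn}\in\supp\alpha_i\text{ whenever }0\le j<k\text{ and }s+j\in\Sigma'\}.
\]

Mollify the indicator of $EB_{kn}^2$ at scale $2^{-kn}$. This gives a function $0\le b\le1$ that equals $1$ on $EB_{kn}$, is supported in $EB_{kn}^3$, and has $\|b\|_{C^d}\lesssim2^{dkn}$. For $0\le j<k$ we have $a_{-jn}B_{kn}a_{jn}\subset B_n$. Points of $\supp b$ therefore satisfy the conditions defining $E$ with $(\supp\alpha_i)B_n^3$ in place of $\supp\alpha_i$. Claim~\ref{claim:count}, applied on each circle, gives
\[
\beta:=\int b\,dg\lesssim(C_02^{-\kappa n})^{\eta k/4}\le2^{-\kappa\eta kn/8}.
\]

For $f$ supported in $X'$, it follows that
\[
\|1_{Y'}\cF f\|^2\le\beta\|f\|^2+\iint f(x)\overline{f(x')}\,K(x-x')\,dx\,dx',
\]
where
\[
K(\tau)=\int_0^L\big(b(g_0u(-\rho v))-\beta\big)\,e(-\tau v)\,dv .
\]
Let $|\tau|\le1$ and $D=1+|\tau|L$. Using \eqref{eq:burger} with an integration by parts, and also \eqref{eq:fft}, we obtain
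\[
|K(\tau)|\lesssim_n2^{dkn}L\min\big(DL^{-c_0},\,D^{-1/6}(\log L)^{1/2}\big).
\]
Combine this with \eqref{eq:sparse}, sum over dyadic $D$, and split the sum at $D=L^{c_0/4}$. The result is
\[
\sup_{x\in X'}\int_{X'}|K(x-x')|\,dx'\lesssim_n2^{dkn}\big(L^{-c_0/2}+L^{-c_0\eta/8}(\log L)^{1/2}\big)\lesssim2^{dkn}L^{-c_1}.
\]
The last quantity is at most $2^{-kn}$, since $k\le\gamma m$. Schur's test now gives $\cN^2\lesssim_n2^{-\kappa\eta kn/8}+2^{-kn}$.
\end{proof}

\section{Upper bound on the overlap}\label{sec:overlap}

We now prove Lemma~\ref{lem:overlap}. Fix $g$, an outcome in $\cA$ and an outcome in $\cB$. Define $X$ and $Y$ by \eqref{eq:XY}, with
\[
\Sigma=\{0\le j<3N/4:Z_j=1\},\qquad \Sigma'=\{j\in I:Z^i_{j-N}=1\}
\]
taken from the first and second outcome, respectively.

Call $s\in\Sigma'$ \emph{poor} if $|\Sigma'\cap[s,s+k)|<\eta k/4$ for some $k\le|I|$. Choosing such intervals greedily from left to right, we cover all poor indices by disjoint intervals of total length at most $2|I|$. So there are at most $\eta|I|/2$ poor indices. At least $\eta|I|/2$ of the indices provided by the hypothesis are therefore not poor.

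Cover these by their heavy windows, again greedily from left to right. We obtain disjoint windows $[s,s+m)$, and to each we attach
\[
k=\min(\lfloor\gamma m\rfloor,|I|).
\]
Lemma~\ref{lem:block} applies to every one of them. A window contains at most $2k/\gamma$ points of $I$, so $\sum k\ge\gamma\eta|I|/4$. For large $r$, each $k$ is at least $\lfloor\gamma m_0\rfloor$. Hence we can choose $m_0$, after $n$, so that $e^{12\pi}C_n\le2^{\kappa\eta kn/32}$ for all of them.

Apply Lemma~\ref{lem:submult} at both ends of each window, and use $\cN\le1$ on all other ranges of scales. This gives
\[
\big\|1_{Y\cap[-4\lambda,4\lambda]}\,\cF\,1_{X\cap[-4,4]}\big\|\lesssim2^{-\kappa\eta n\sum k/32}\le2^{-\kappa\gamma\eta^2\delta nN/128}.
\]
Our last requirement on $n$ is $\kappa\gamma\eta^2\delta n\ge384$, which makes the right side at most $2^{-3N}$.

There are at most $2^{2N}$ pairs $(\Sigma,\Sigma')$. If $p_\cA(gk_\theta)>0$, then $\theta$ belongs to the set $X$ of some outcome in $\cA$, and likewise for $\cB$ and $Y$. On the line, the operator $\cU_\R=\exp(i\partial_\theta^2/4r)$ has kernel $(r/\pi i)^{1/2}e^{ir(\theta-\theta')^2}$. Up to unimodular factors on either side, it is $\cF$ in the variable $\xi=\lambda\theta'$. A union bound therefore yields
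\begin{equation}\label{eq:line}
\big\|1_{\{|\theta'|\le4,\ p_\cB(gk_{\theta'})>0\}}\ \cU_\R\ 1_{\{|\theta|\le4,\ p_\cA(gk_\theta)>0\}}\big\|\lesssim2^{-N},
\end{equation}
uniformly in $g$.

To return to the circle, use a partition of unity to split $\theta\mapsto(p_\cA\Phi_+)(gk_\theta)$ into boundedly many functions $f$ supported in short arcs. Let $\chi$ be a cutoff on a slightly larger arc, equal to $1$ on the support of $f$. Duhamel's formula and the identity $[\partial^2,\chi]=2\chi'\partial+\chi''$ give
\[
\|\cU f-\chi\,\cU_\R f\|\lesssim r^{-1}\|f\|_{H^1}.
\]
Since $\|V(p_\cA\Phi_+)\|\lesssim Nr^{3/4}$, this error is $o(1)$ after averaging over $g$. Together with \eqref{eq:line}, this proves the first part of \eqref{eq:overlap}.

For the second part, put $\sigma=\prob_+(\cA)+\prob_-(\cB)$ and $\Psi=\cU p_\cA\Phi_++p_\cB\Phi_-$. Then $\langle\Psi,\Phi_-\rangle=\sigma$, while $\|\Psi\|^2\le\sigma+o(1)$. By Cauchy--Schwarz, $\sigma\le1+o(1)$. \qed

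\section{Rising sun bound}\label{sec:sun}

This section is deterministic. The argument is that of F.~Riesz's rising sun lemma, modified for windows of limited length.

Let $(Z_j)$ be a sequence in $\{0,1\}$ that vanishes outside $[0,T)$. Fix integers $N/4\le\Lambda\le N/2$, $N/2\le N_1\le N$ and $1\le k\le N$. Let $W$ be the set of starting points of heavy windows of length at most $\Lambda$. Let $A_t$ be the average of $Z$ over $[t,t+k)$, and put
\[
|Z|=\sum_tZ_t,\qquad J=\#\{t:Z_t=1,\ Z_{t+1}=0\},\qquad \mathcal D=\sum_t(A_t+A_{t+N_1}-1)_+ .
\]

\begin{lemma}\label{lem:sun}
With an absolute constant $C$,
\[
|W\cap[0,T)|\ge\Big(1+(1-\vartheta)\frac\Lambda N\Big)|Z|-C\Big(\mathcal D+J+\frac{kT}N+N\Big).
\]
\end{lemma}

\begin{proof}
Let $F(t+1)-F(t)=Z_t-\vartheta$, and put $F^*(t)=\max_{[t,t+\Lambda]}F$. A window $[s,s')$ is heavy exactly when $F(s')=\max_{[s,s']}F$. So $t\in W$ exactly when $F(t')\ge F(t)$ for some $t<t'\le t+\Lambda$. Let $R$ be the set of $t$ for which $[t-\Lambda,t+1)$ is heavy. We have
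\[
F^*(t+1)-F^*(t)=\big(F(t+\Lambda+1)-F^*(t)\big)_+-\big(F(t)-F^*(t+1)\big)_+ .
\]
The first term is at most $(1-\vartheta)1_R(t+\Lambda)$. The second equals $\vartheta$ if neither $t$ nor $t+1$ lies in $W$. Every run of $W$ ends at an index counted by $J$. Summing over $0\le t<T$, we obtain
\begin{equation}\label{eq:sun}
\vartheta\,|W\cap[0,T)|\ge|Z|-(1-\vartheta)|R|-J-O(N).
\end{equation}

It remains to bound $|R|$. Break $R$ into maximal chains $t_1<\dots<t_p$ whose consecutive gaps are at most $\Lambda$. To such a chain associate the \emph{cluster} $[t_1-\Lambda,t_p]$. The clusters are disjoint, so there are $O(1+T/N)$ of them.

Consider a cluster of length $\ell$ containing $z$ ones. It is a concatenation of terminal segments of heavy windows, so $z\ge\vartheta\ell$. Every point of $R$ carries a one, and at least $\vartheta\Lambda-1$ ones precede $t_1$. Hence
\begin{equation}\label{eq:cluster}
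p\le z-\vartheta\Lambda+1\le\Big(1-\frac{\vartheta\Lambda}N\Big)z+(z-N)_++1 .
\end{equation}

Suppose $z>N$. Sum $Z_t+Z_{t+N_1}-1$ over those $t$ for which both indices lie in the cluster. If $\ell\le2N_1$, the sum is at least $z-N_1$. If $\ell>2N_1$, it is at least
\[
2z-\ell-N_1\ge2z-\tfrac32\ell\ge z/5 .
\]
Replacing $Z$ by $A$ changes the sum by $O(k)$. Thus $(z-N)_+$ is at most five times the cluster's contribution to $\mathcal D$, plus $O(k)$. Summing \eqref{eq:cluster} over clusters gives
\[
|R|\le\Big(1-\frac{\vartheta\Lambda}N\Big)|Z|+5\mathcal D+O\Big(\frac{kT}N+N\Big).
\]
Substituting this into \eqref{eq:sun} proves the lemma.
\end{proof}

\section{Collecting the bounds and proving Theorem~\ref{thm:main}}\label{sec:collect}

Put $\Lambda=\lfloor(\frac12-3\eta)N\rfloor$, and define $W$ from the random itinerary $(Z_j)$ as in Section~\ref{sec:sun}. Let $W^*\subset W$ be the set of starting points of heavy windows with length in $[m_0,\Lambda]$. Let $W^\circ\subset W^*$ correspond to lengths in $[m_0,4m_0]$. In this section, the constants in $O(\eta)$ are absolute.

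\subsection*{Short windows can be ignored}
Suppose first that $g$ has law $\mu$. The sequence $|Z_j-1_{S_0}(g)|$ is then stationary with mean at most $\eta$. By the maximal ergodic theorem, outside an event of probability $10\eta$, the averages of $Z$ over $[0,m)$ are either all at most $1/10$ or all at least $9/10$. In the first case, no heavy window starts at $0$. In the second, $F(4m_0)-F(0)\ge m_0/5$. As the increments of $F$ are at most $1/6$, its maximum on $[0,4m_0]$ is attained beyond $m_0$, so $0\in W^\circ$.

Note that $Z_0=1$ makes $[0,1)$ heavy. Lemma~\ref{lem:lifts}, applied to events with indices in $[0,4m_0)$, therefore gives
\begin{equation}\label{eq:short}
\prob_+(0\in W\setminus W^*)\le10\eta+o(1),\qquad \prob_+(Z_0=1,\ 0\notin W^\circ)\le10\eta+o(1).
\end{equation}
Similarly, Claims~\ref{claim:thin} and~\ref{claim:stat} give, up to errors $o(1)$,
\begin{equation}\label{eq:means}
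\E_+Z_0\ge w_0-\eta,\qquad \prob_+(Z_0\ne Z_1)\le2\eta,\qquad \E_-Z^1_0\ge1-w_L-2\eta .
\end{equation}

\subsection*{Upper bound on the density of $W$}
Let $I$ be the interval of length $\lfloor\eta N\rfloor$ beginning at $\lceil(\frac14+\eta)N\rceil$. Windows of length at most $\Lambda$ that start in $I$ lie in $D_+$, and $I-N\subset D_-$. Let $x$ be the density of $W^*$ in $I$, and $y$ the average of $Z^1$ over $I-N$. For each $v\in[0,1]$, Lemma~\ref{lem:overlap} gives
\[
\prob_+(x\ge v)+\prob_-(y\ge1+\eta-v)\le1+o(1).
\]
Integrating over $v$, we get $\E_+x+\E_-y\le1+\eta+o(1)$. By stationarity, \eqref{eq:short} and \eqref{eq:means},
\begin{equation}\label{eq:upper}
\prob_+(0\in W)\le w_L+O(\eta)+o(1).
\end{equation}

\subsection*{Stays do not last longer than an Ehrenfest time}
Let $A_t$ again denote the average of $Z$ over $[t,t+k)$, and set $v_k=\E_+A_0^2$. Stationarity gives
\[
v_{2k}=v_k-\tfrac14\E_+(A_0-A_k)^2+o(1).
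\]
The range $[\delta N,\eta N]$ contains at least $\eta^{-6}$ powers of $2$. So for large $r$, one of them satisfies $\E_+(A_0-A_k)^2\le5\eta^6$. Fix that $k$, and put
\[
t=\lfloor3N/4\rfloor-2k,\qquad N_1=N-3k .
\]
The blocks of length $k$ beginning at $t$, $t-N$ and $t-N_1$ lie in $D_+$, $D_-$ and $D_+\cap D_-$, respectively. Claim~\ref{claim:stat} and the triangle inequality give
\begin{equation}\label{eq:stable}
\prob_-\big(|A_{t-N}-A_{t-N_1}|>\eta\big)\le49\eta^4
\end{equation}
for large $r$.

Let $A^\circ$ be the density of $W^\circ$ in $[t,t+k)$. For $v\in\eta\Z\cap[0,1]$, consider the events
\begin{gather*}
\cA=\{A^\circ\ge v\},\qquad \cC=\{A_{t-N_1}\ge1-v+2\eta\},\\
\cB=\cC\cap\{A_{t-N}\ge1-v+\eta\}.
\end{gather*}
Given $g$, the events $\cA$ and $\cC$ are independent. By unitarity and Claim~\ref{claim:stat},
\[
\prob_+(\cA\cap\cC)=\langle\cU p_\cA\Phi_+,\ \cU p_\cC\Phi_+\rangle
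=\big\langle\cU p_\cA\Phi_+,\ (p_\cB+p_{\cC\setminus\cB})\Phi_-\big\rangle+o(1).
\]
The contribution of $\cB$ is $o(1)$ by Lemma~\ref{lem:overlap} with $i=0$. That of $\cC\setminus\cB$ is at most $7\eta^2$, by \eqref{eq:stable} and Cauchy--Schwarz. Summing over $v$ shows that $A^\circ+A_{t-N_1}\ge1+3\eta$ with probability $O(\eta)+o(1)$. Together with \eqref{eq:short}, this gives
\begin{equation}\label{eq:defect}
\E_+(A_{t-N_1}+A_t-1)_+=O(\eta)+o(1).
\end{equation}

\subsection*{Lower bound on the density of $W$}
To make the boundary term in Lemma~\ref{lem:sun} negligible, we build an auxiliary sequence of length $T=\lceil N/\eta\rceil$ by the usual Markov extension. Let $P$ be the $\prob_+$-law of the word $(Z_j)_{j\in D_+}$, and let $q$ be its length. Draw the first $q$ letters from $P$. Draw each subsequent letter from the conditional law, under $P$, of the last letter given the preceding $q-1$. Where that law is undefined, use any letter.

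By stationarity, the two marginals of $P$ on $q-1$ consecutive letters differ by $O(Nr^{-\delta/2})$ in total variation. By induction, any $q$ consecutive letters of the new sequence have a law within $O(TNr^{-\delta/2})=o(1)$ of $P$.

Extend this sequence by zeros, apply Lemma~\ref{lem:sun}, and take expectations. Apart from $O(N)$ indices near the ends, each summand depends on at most $q$ consecutive letters, so it can be evaluated under $\prob_+$. By \eqref{eq:means} and \eqref{eq:defect}, and since $k\le\eta N$,
\begin{equation}\label{eq:lower}
\prob_+(0\in W)\ge\Big(1+\big(\tfrac16-\eta\big)\big(\tfrac12-3\eta\big)\Big)w_0-O(\eta)-o(1).
\end{equation}

Compare \eqref{eq:upper} with \eqref{eq:lower}, let $r\to\infty$, and then let $\eta\to0$. We obtain $w_L\ge\frac{13}{12}w_0$. Since $w_L+w_0\le1$, it follows that $w_0\le12/25$. \qed

\section{Conclusion}\label{sec:conc}

Theorem~\ref{thm:main} shows that the half-scarred states of \cite{FND} have no analogue on any compact hyperbolic surface, by an explicit margin independent of the surface. The conjectured value of $w_0$ is $0$, and we do not expect $12/25$ to be sharp.

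Two inputs determine the constant. The exponent $1/6$ in \eqref{eq:fft} sets the density $5/6$ required of a heavy window, and any improvement of that exponent would improve the theorem. The limit $N/2$ on the length of a window comes from relating the two lifts by a multiplier with quadratic phase, which is what reduces the problem to the Fourier transform. Longer windows would call for the exact intertwining operator and for horocycle integrals with nonlinear twists.

The theorem says nothing about a semiclassical measure all of whose ergodic components have positive entropy. It would also be interesting to have a version in variable curvature, where one would need a substitute for \eqref{eq:fft}.

\end{document}
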